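\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\La}{\Lambda}
\newcommand{\sExt}{\mathcal{E}\mathit{xt}}
\newcommand{\sHom}{\mathcal{H}\mathit{om}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\uHom}{\underline{Hom}}
\DeclareMathOperator{\uExt}{\underline{Ext}}
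\DeclareMathOperator{\RuHom}{R\underline{Hom}}
\DeclareMathOperator{\grmod}{grmod}
\DeclareMathOperator{\GrMod}{GrMod}
\DeclareMathOperator{\fmod}{mod}
\DeclareMathOperator{\tails}{tails}
\DeclareMathOperator{\gldim}{gldim}
\DeclareMathOperator{\GKdim}{GKdim}
\DeclareMathOperator{\add}{add}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Complete Families of Sklyanin Algebras]{Complete Families of Sklyanin Algebras and the Cohen-Macaulay Problem for Noetherian Calabi-Yau Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we show that a noetherian graded Calabi-Yau algebra need not be Cohen-Macaulay, even if it is prime and Auslander regular. Our examples are homogeneous coordinate rings of families of Sklyanin planes over $\PP^1$. Their Beilinson algebras are Fano algebras of dimension 3 with six simple modules which realize infinitely many Euler forms, so noetherian noncommutative Fano threefolds are not bounded. We will also obtain an AS-Gorenstein domain of finite Cohen-Macaulay representation type which is not a hypersurface.
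\end{abstract}

\maketitle

\section{Introduction}

A commutative regular ring is Cohen-Macaulay, and its dimension can be measured either by the lengths of projective resolutions or by growth. Whether this remains true for noncommutative graded algebras is one of the basic problems arising from the work of Artin and Schelter \cite{AS}. A noetherian AS-regular algebra $A$ is expected to be Auslander regular and Cohen-Macaulay, and in particular to satisfy $\GKdim A=\gldim A$ (see the survey \cite{Ro}). This is known in dimension 3 \cite{ATV2}, \cite{Le} and for PI algebras \cite{SZ}. The same problem arises for the non-connected versions of AS-regular algebras, namely graded (skew) Calabi-Yau algebras and the AS-regular algebras over a finite dimensional algebra of \cite{MM}. The study of their growth was begun by Reyes and Rogalski. For quiver algebras of finite GK-dimension graded by path length, they obtained the expected equality in dimension 2, and in dimension 3 when the incidence matrix is normal and the GK-dimension is at least 3 \cite[Theorem 1.2, Theorem 1.3]{RR}. See \cite{Kab}, \cite{Kay} for recent work on related questions.

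In this paper, we settle the Cohen-Macaulay problem for noetherian graded Calabi-Yau algebras in the negative, in every dimension $d\geq 4$. The smallest example is given by the quiver with two arrows $u,v:0\to 1$ and three arrows $x,y,z:1\to 0$, subject to the relations
\begin{equation}\label{eq.rel}
\begin{gathered}
uxv-vxu,\qquad uyv-vyu,\qquad uzv-vzu,\\
yuz+zvy+xcx,\qquad zux+xvz+ycy,\qquad xuy+yvx+zcz,
\end{gathered}
\end{equation}
where $c=2u+4v$ (Theorem \ref{thm.quiver}). It is the first member of a sequence of noetherian, prime, Auslander regular Calabi-Yau algebras of dimension 4 whose GK-dimension is 6 (Theorem \ref{thm.main}). These algebras stay noetherian under tensor products, so the difference between the two dimensions can be arbitrarily large (Corollary \ref{cor.tensor}). Our examples are not connected. We do not settle the problem for connected algebras, nor in dimension 3.

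The method shares its use of ampleness with that of Mori and Ueyama \cite{MU}. To study a singular algebra $S^G$, they keep the category $\tails S^G$ fixed and enlarge its structure sheaf. Ampleness shows that the new homogeneous coordinate ring is noetherian, and in good cases it is the skew Calabi-Yau algebra $S*G$, from which $S^G$ is recovered by an idempotent $e$ with $\dim_k S*G/(e)<\infty$. We make a similar enlargement in a situation with no group. Since only finitely many points of $\PP^2$ fail to define a regular Sklyanin algebra, there are non-constant families $\cA$ of regular Sklyanin algebras over the whole of $\PP^1$. The ring of global sections of $\cA$ plays the role of $S^G$, and we enlarge $\cA$ to $(\cO\oplus\cO(1))\otimes\cA$, as Van den Bergh \cite{V2} does for flopping curves. The homological dimension is then a local invariant, equal to $3+1$. The growth is a global invariant, governed by the degrees of the vector bundles $\cA_n$, and these grow like $n^5$.

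Excess growth is already known outside the class of graded regular algebras. The group algebra of the integral Heisenberg group has global dimension 3 and GK-dimension 4, and Artin and Van den Bergh \cite{AV} found twisted homogeneous coordinate rings of surfaces of GK-dimension 5 (see also \cite{Ke}). The latter rings are the closest precursors of our examples (Remark \ref{rem.AV}).

There are two further consequences. Smooth Fano varieties of a given dimension form finitely many families \cite{KMM}, and the classification of noncommutative Fano threefolds with four exceptional objects is studied in \cite{LO}. We show that, with six exceptional objects, infinitely many Euler forms occur even if the coordinate ring is required to be noetherian (Theorem \ref{thm.fano}). In the last section, we study the corner ring of the algebra \eqref{eq.rel}. It is a connected AS-Gorenstein domain with only four indecomposable graded maximal Cohen-Macaulay modules up to shift. In contrast to Herzog's theorem for commutative rings \cite{He}, it is not a hypersurface (Theorem \ref{thm.cm}).

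\subsection{Terminologies and Notations}

The base field $k$ is algebraically closed of characteristic 0. Graded algebras are $\NN$-graded, modules are right modules, and noetherian means noetherian on both sides. We write $A^o$ for the opposite algebra, $A^e=A^o\otimes_kA$, and $D$ for the graded $k$-dual. The category of graded $A$-modules is $\GrMod A$, and $\grmod A$ consists of the finitely generated ones. The shift is given by $M(n)_i=M_{n+i}$, and $\uExt^i(M,N)=\bigoplus_n\Ext^i(M,N(n))$.

Let $A$ be noetherian. We call $M\in\grmod A$ torsion if $M_n=0$ for $n\gg0$, and write $\pi:\grmod A\to\tails A$ for the quotient by the torsion modules. We write $M\approx N$ if $\pi M\cong\pi N$. We call $A$ a graded isolated singularity if $\tails A$ has finite global dimension. A noetherian connected graded algebra $A$ is AS-Gorenstein of dimension $d$ and of Gorenstein parameter $\ell$ if, on each side, it has finite injective dimension and $\RuHom_A(k,A)\cong k(\ell)[-d]$. It is AS-regular if moreover $\gldim A<\infty$.

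\begin{definition}
Let $A$ be a noetherian algebra. The grade of a finitely generated module $M$ is $j_A(M)=\inf\{i\mid \Ext^i_A(M,A)\neq0\}$.
\begin{enumerate}
\item $A$ satisfies the Auslander condition if $j(N)\geq i$ for every finitely generated left or right module $M$, every $i$, and every submodule $N$ of $\Ext^i(M,A)$. It is Auslander regular if moreover $\gldim A<\infty$.
\item $A$ is Cohen-Macaulay if $j(M)+\GKdim M=\GKdim A<\infty$ for every finitely generated left or right module $M\neq0$.
\end{enumerate}
\end{definition}

Over an Auslander regular algebra, the modules of grade at least $i$ form a Serre subcategory (see \cite[Section 4]{Le}). For a noetherian graded algebra of finite global dimension, it suffices to check the Auslander condition for graded $M$ and $N$ (\cite{Ek}, \cite[Theorem 3.1]{Le}).

\begin{definition}
A locally finite graded algebra $A\neq 0$ is graded bimodule Calabi-Yau of dimension $d$ and of Gorenstein parameter $\ell$ if $A$ is a perfect $A^e$-module and $\RuHom_{A^e}(A,A^e)\cong A(\ell)[-d]$ in $\cD(\GrMod A^e)$.
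\end{definition}

For such an algebra, $\gldim A=d$, and every finite dimensional graded module $M$ satisfies
\begin{equation}\label{eq.dual}
\RuHom_A(M,A)\cong DM(\ell)[-d]
\end{equation}
(see \cite[Proposition 2.4]{AIR} and its proof).

\subsection{Conventions on Sklyanin Algebras}

We write $(x_1,x_2,x_3)=(x,y,z)$. For $p=(a:b:c)\in\PP^2$, let $S_p=k\langle x,y,z\rangle/(f_1,f_2,f_3)$ where
$$f_1=ayz+bzy+cx^2,\qquad f_2=azx+bxz+cy^2,\qquad f_3=axy+byx+cz^2.$$
If we write $f_i=\sum_{j,l}w_{ijl}x_jx_l$, then $w_{ijl}=w_{jli}$. The two $3\times3$ matrices
\begin{equation}\label{eq.mat}
\Big(\sum_jw_{ijl}x_j\Big)_{i,l},\qquad \Big(\sum_lw_{ijl}x_l\Big)_{i,j},
\end{equation}
viewed over the polynomial ring, both have determinant
\begin{equation}\label{eq.cubic}
(a^3+b^3+c^3)xyz-abc(x^3+y^3+z^3).
\end{equation}
Let $Z\subset\PP^2$ consist of the three coordinate points, the nine points with $a^3=b^3=c^3$, and the nine points with $abc=a^3+b^3+c^3=0$. If $p\notin Z$, then \eqref{eq.cubic} defines a curve $E_p$, which is a smooth cubic or a triangle.

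\begin{theorem}\textnormal{(\cite[Theorem 1, Theorem 6.8, Theorem 8.1]{ATV1}, \cite[Theorem 3.9]{ATV2}, \cite[Corollary 6.2]{Le})}\label{thm.atv}
Let $p\notin Z$.
\begin{enumerate}
\item $S_p$ is a noetherian Koszul AS-regular algebra of dimension 3 with Hilbert series $(1-t)^{-3}$. It is an Auslander regular domain.
\item The matrices \eqref{eq.mat} have rank at least 2 at every point of $\PP^2$, and the bilinear forms $f_1,f_2,f_3$ cut out the graph of an automorphism $\sigma$ of $E_p$.
\item The natural map from $S_p$ to the twisted homogeneous coordinate ring $B(E_p,\sigma,\cO_{E_p}(1))$ is surjective, and its kernel is $gS_p=S_pg$ for an element $g\neq 0$ of degree 3.
\end{enumerate}
\end{theorem}

The line $c=2a+4b$ does not meet $Z$. Indeed, every point of $Z$ has coordinates which are zero or roots of unity. Viewing these as complex numbers, the equation $c=2a+4b$ would give $|c|\geq2$ unless $a=b=c=0$.

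\section{Ampleness}

Let $\cC$ be a $k$-linear abelian category, $\cG\in\cC$ an object and $s$ an autoequivalence. Following \cite{AZ}, we form the graded algebra
$$B(\cC,\cG,s)=\bigoplus_{n\in\NN}\Hom_{\cC}(\cG,s^n\cG),$$
where $\alpha\beta=s^n(\alpha)\circ\beta$ for $\beta$ of degree $n$. One of the two conditions defining the ampleness of $(\cG,s)$ is the following.

\smallskip\noindent
(A2) For every epimorphism $\cM\to\cN$ in $\cC$, the map $\Hom_{\cC}(\cG,s^n\cM)\to\Hom_{\cC}(\cG,s^n\cN)$ is surjective for $n\gg0$.
\smallskip

The next two lemmas are due to Artin and Zhang \cite[Theorem 4.5]{AZ} and to Artin, Tate and Van den Bergh \cite[Lemma 8.2]{ATV1}. We recall the proofs because our degree zero parts are not always finite dimensional.

\begin{lemma}\label{lem.AZ}
Let $B=B(\cC,\cG,s)$. If $\cG$ is a noetherian object, each $B_n$ is a noetherian right $B_0$-module, and \textnormal{(A2)} holds, then $B$ is right noetherian.
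\end{lemma}

\begin{proof}
It is enough to show that a graded right ideal $I$ is finitely generated. Each element of $I_r$ gives a morphism $s^{-r}\cG\to\cG$. The sum $\cN\subset\cG$ of all their images is the sum of the images of finitely many $\alpha_i\in I_{r_i}$. Since $I_n\subset\Hom_{\cC}(\cG,s^n\cN)$, applying (A2) to $\bigoplus_is^{-r_i}\cG\to\cN$ gives $I_n=\sum_i\alpha_iB_{n-r_i}$ for $n\gg0$. The finitely many remaining $I_n$ are finitely generated over $B_0$.
\end{proof}

\begin{lemma}\label{lem.normal}
Let $A$ be a graded algebra and $g$ a homogeneous element of positive degree such that $gA=Ag$. If $A/gA$ is right noetherian, then so is $A$.
\end{lemma}

\begin{proof}
If not, let $I$ be maximal among the graded right ideals which are not finitely generated. The graded right ideal $K=\{\alpha\mid \alpha g\in I\}$ contains $I$, so $K/I$ is finitely generated. Hence $(I\cap Ag)/Ig=Kg/Ig$ is finitely generated. Since $I/(I\cap Ag)$ is also finitely generated, $I=I'+Ig$ for a finitely generated graded right ideal $I'$. Induction on the degree gives $I=I'$, a contradiction.
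\end{proof}

\subsection{Complete Families of Sklyanin Algebras}

Let $\PP^1=\operatorname{Proj}k[u,v]$, with structure sheaf $\cO$. The symbol $\cO(j)$ always denotes the line bundle of degree $j$, while $\cM(n)$ denotes the shift of a graded module $\cM$. From now on, we fix an integer $m\geq1$ and forms $a,b,c\in k[u,v]$ of degree $3m-2$ which define a morphism
$$p=(a:b:c):\PP^1\to\PP^2\setminus Z.$$
For example, we may take $a=u^{3m-2}$, $b=v^{3m-2}$ and $c=2a+4b$.

\begin{definition}
Let $\cA_1=\cO(m)x\oplus\cO(m)y\oplus\cO(m)z$. We define the sheaf of graded $\cO$-algebras $\cA$ to be the quotient of the tensor algebra of $\cA_1$ by the ideal generated by the image of
$$(f_1,f_2,f_3):\cO(2-m)^3\to\cA_1\otimes\cA_1.$$
\end{definition}

The fiber of $\cA$ at a closed point $q$ is $S_{p(q)}$. Hence $\cA_n$ has constant fiber dimension, and it is a vector bundle of rank $\binom{n+2}{2}$. A bounded complex of vector bundles which is exact on every fiber is exact, so the Koszul resolutions of the fibers give an exact sequence
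\begin{equation}\label{eq.kos}
0\to\cO(2)\otimes\cA(-3)\to\cO(2-m)^3\otimes\cA(-2)\to\cO(m)^3\otimes\cA(-1)\to\cA\to\cO\to0.
\end{equation}
Here the leftmost line bundle is spanned by $\sum_i x_if_i$ in $\cA_1^{\otimes3}$, and has degree $3m-(3m-2)=2$. Since $\cA_n$ is a quotient of a direct sum of copies of $\cO(mn)$, and $H^1$ is right exact on a curve,
\begin{equation}\label{eq.van}
H^1(\cA_n\otimes\cO(j))=0\qquad\text{if } mn+j\geq-1.
\end{equation}
Note that $\cA^o$ is the family defined by $(b:a:c)$, which also avoids $Z$. So every result on right modules has a counterpart for left modules.

The use of ampleness with coefficients in the next lemma follows \cite[Proposition 4.13]{ASZ}.

\begin{lemma}\label{lem.local}
If $U\subset\PP^1$ is a non-empty affine open subset and $C$ is a right noetherian $k$-algebra, then $\cA(U)\otimes_kC$ is right noetherian.
\end{lemma}

\begin{proof}
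The ring $\cO(U)$ is a principal ideal domain, and we trivialize $\cO(1)$ on $U$. Let $X\subset U\times\PP^2$ be defined by \eqref{eq.cubic}. It is a flat family of reduced plane cubics over $U$. Let $\Gamma\subset U\times\PP^2\times\PP^2$ be defined by the bilinear forms $f_i$. By Theorem \ref{thm.atv} (2), each matrix in \eqref{eq.mat} has an invertible $2\times2$ minor near every point of $U\times\PP^2$. Solving two of the three equations by Cramer's rule, we see that both projections $\Gamma\to U\times\PP^2$ are isomorphisms onto $X$. Thus $\Gamma$ is the graph of an automorphism $\sigma$ of $X$ over $U$.

Let $\cL$ be the pullback of $\cO_{\PP^2}(1)$ to $X$, and $\cL_n=\cL\otimes\sigma^*\cL\otimes\cdots\otimes(\sigma^{n-1})^*\cL$. For $j\geq0$, the line bundle $\cL^{-j}\otimes\cL_n$ has degree at least $n-3j$ on every component of every fiber. By Serre duality, a line bundle of positive degree on every component of a reduced plane cubic has no $H^1$. By cohomology and base change,
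\begin{equation}\label{eq.Xvan}
H^1(X,\cL^{-j}\otimes\cL_n)=0\qquad\text{if } n>3j.
\end{equation}
Let $B=\bigoplus_{n\in\NN}H^0(X,\cL_n)$ be the twisted homogeneous coordinate ring. Then $B_0=\cO(U)$, and by \eqref{eq.Xvan}, each $B_n$ is a finitely generated free $\cO(U)$-module whose formation commutes with passage to the fibers.

Let $\cC$ be the category of quasi-coherent, locally finitely generated right $\cO_X\otimes_kC$-modules. Its objects are noetherian by the Hilbert basis theorem. If $s(\cF)=\sigma_*(\cF\otimes\cL)$, then
$$\Hom_{\cC}(\cO_X\otimes_kC,s^n\cF)=H^0(X,\cF\otimes\cL_n),\qquad B(\cC,\cO_X\otimes_kC,s)=B\otimes_kC.$$
Every $\cF\in\cC$ is generated by a coherent $\cO_X$-submodule, so it is a quotient of a finite direct sum of copies of $\cL^{-j}\otimes_kC$ for some $j\geq0$. As $H^2(X,-)$ vanishes on quasi-coherent sheaves, \eqref{eq.Xvan} gives $H^1(X,\cF\otimes\cL_n)=0$ for $n\gg0$. Applied to the kernel of an epimorphism, this proves (A2). Hence $B\otimes_kC$ is right noetherian by Lemma \ref{lem.AZ}.

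The $f_i$ vanish on $\Gamma$, so there is a graded homomorphism $\cA(U)\to B$. On each fiber it is the map of Theorem \ref{thm.atv} (3), so it is surjective by Nakayama's lemma. Its kernel $J$ is a direct summand of $\cA(U)$ as a graded $\cO(U)$-module, so the formation of $J$ commutes with passage to the fibers. In particular, $J_3$ is free of rank one, say with generator $g$. The inclusions of $g\cA(U)$ and $\cA(U)g$ into $J$ are surjective on every fiber, so they are equalities. The result follows from Lemma \ref{lem.normal} applied to $g\otimes1$.
\end{proof}

Let $\grmod(\cA\otimes_kC)$ be the category of quasi-coherent, locally finitely generated graded right $\cA\otimes_kC$-modules, where $C$ has degree 0. By Lemma \ref{lem.local}, it is an abelian category of noetherian objects. We define torsion modules, $\tails\cA$ and $\approx$ as before.

\begin{lemma}\label{lem.serre}
Let $C$ be a right noetherian $k$-algebra and $\cM\in\grmod(\cA\otimes_kC)$. For each $j\in\ZZ$, we have $H^1(\cM_n\otimes\cO(j))=0$ for $n\gg0$. If $C=k$, then $\cM_n$ is globally generated for $n\gg0$.
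\end{lemma}

\begin{proof}
Since $\cM$ is noetherian, it is generated by finitely many coherent $\cO$-submodules of its graded pieces. So it is a quotient of a finite direct sum of modules $\cO(i)\otimes\cA(r)\otimes_kC$, and the first statement follows from \eqref{eq.van}. A coherent sheaf $\cF$ on $\PP^1$ with $H^1(\cF\otimes\cO(-1))=0$ is globally generated, which gives the second.
\end{proof}

\subsection{A Homogeneous Coordinate Ring}

We now enlarge the structure sheaf of $\tails\cA$ (cf. \cite[Theorem 2.5]{MU}).

\begin{definition}
Let $\cT=\cO\oplus\cO(1)$. We define
$$\La=B(\grmod\cA,\cT\otimes\cA,(1))=H^0(\cT\otimes\cA\otimes\cT^\vee).$$
The summands $\cO$ and $\cO(1)$ give idempotents $e_0,e_1\in\La_0$ with $e_i\La e_j=H^0(\cA\otimes\cO(i-j))$.
\end{definition}

The algebra $\La$ is locally finite, and $\La_0$ is the Kronecker algebra. By \eqref{eq.van},
\begin{equation}\label{eq.tilt}
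H^1(\cT\otimes\cA\otimes\cT^\vee)=0.
\end{equation}
The functor $F(\cM)=H^0(\cM\otimes\cT^\vee)$ from graded $\cA$-modules to graded $\La$-modules has the left adjoint $G(M)=M\otimes_\La(\cT\otimes\cA)$. We write $F'$ and $G'$ for the corresponding functors on left modules.

\begin{theorem}\label{thm.noeth}
The following hold.
\begin{enumerate}
\item If $C$ is a right (resp. left) noetherian $k$-algebra, then so is $\La\otimes_kC$. In particular, $\La$ is noetherian.
\item $\La$ is prime.
\item $F$ and $G$ induce quasi-inverse equivalences between $\tails\cA$ and $\tails\La$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By Lemma \ref{lem.serre}, the pair $(\cT\otimes\cA\otimes_kC,(1))$ satisfies (A2) in $\grmod(\cA\otimes_kC)$, so Lemma \ref{lem.AZ} applies. Since $\cT^\vee\cong\cT\otimes\cO(-1)$, the algebra $\La^o$ arises from $\cA^o$ by the same construction. This gives the left-hand version.

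(2) The four spaces $e_i\La e_j$ are non-zero. A product of non-zero elements of $e_i\La e_j$ and $e_j\La e_l$ is non-zero, because its value at a general point $q$ is a product of non-zero elements in the domain $S_{p(q)}$. Hence $\La$ is prime.

(3) Lemma \ref{lem.serre} shows that $F$ takes an exact sequence to a sequence which is exact in large degrees, and that $F(\cM)$ vanishes in large degrees if and only if $\cM$ does. For $r\gg0$, the module $\cM_{\geq r}$ is generated by the global sections of $\cM_r$. So there is a map $\cA(-r)^h\to\cM$ with torsion cokernel, and $F(\cM)$ is finitely generated.

The unit $M\to FG(M)$ is an isomorphism for projective $M$. Using a projective presentation, we see that it is an isomorphism in large degrees for every $M\in\grmod\La$. By the first paragraph, a morphism in $\grmod\cA$ is an isomorphism in large degrees if and only if its image under $F$ is. It follows that $G$ preserves such morphisms, and that the counit $GF(\cM)\to\cM$ is one of them. This proves the claim.
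\end{proof}

\section{Auslander Regular Calabi-Yau Algebras}

In this section, we will show that the homological properties of $\La$ can be read off locally on $\PP^1$. We then compute its growth.

\subsection{The Calabi-Yau Property}

Let $\cE=\cA^o\otimes_\cO\cA$. The next lemma is the relative version of the self-duality of the resolution attached to a superpotential (cf. \cite{Bo}).

\begin{lemma}\label{lem.rel}
The $\cE$-module $\cA$ has a finite resolution by finite direct sums of modules $\cO(j)\otimes\cE(r)$. Moreover, $\sExt^i_{\cE}(\cA,\cE)=0$ for $i\neq3$, and $\sExt^3_{\cE}(\cA,\cE)\cong\cO(-2)\otimes\cA(3)$ as graded bimodules.
\end{lemma}

\begin{proof}
Put
$$\cV_0=\cO,\qquad \cV_1=\bigoplus_i\cO(m)\xi_i,\qquad \cV_2=\bigoplus_i\cO(2-m)\rho_i,\qquad \cV_3=\cO(2)\omega,$$
with $\cV_r$ in degree $r$, and let $\cK_r=\cA\otimes\cV_r\otimes\cA$. We view $x_i$ as a section of $\cA_1\otimes\cO(-m)$ and $w_{ijl}$ as a section of $\cO(3m-2)$. Then the formulas
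$$d_1(\xi_i)=x_i\otimes1-1\otimes x_i,\quad d_2(\rho_i)=\sum_{j,l}w_{ijl}(x_j\xi_l+\xi_jx_l),\quad d_3(\omega)=\sum_i(x_i\rho_i-\rho_ix_i)$$
define a complex of bimodules $\cK_\bullet$ on $\PP^1$. Its fibers are the Koszul bimodule resolutions of the algebras $S_{p(q)}$ (see \cite[Section 3]{V1}), so it is a resolution of $\cA$.

The dual $\sHom_{\cE}(\cK_r,\cE)$ is $\cA\otimes\cV_r^\vee\otimes\cA$, and the dual of a map $\lambda\mapsto\alpha\mu\beta$ between free bimodules is $\mu^*\mapsto\beta\lambda^*\alpha$. Using $w_{ijl}=w_{jli}$, we find that the dual differentials are
$$1^*\mapsto-\sum_i(x_i\xi_i^*-\xi_i^*x_i),\quad \xi_i^*\mapsto\sum_{j,l}w_{ijl}(x_j\rho_l^*+\rho_j^*x_l),\quad \rho_i^*\mapsto-(x_i\omega^*-\omega^*x_i).$$
The assignment $1^*\mapsto\omega$, $\xi_i^*\mapsto\rho_i$, $\rho_i^*\mapsto\xi_i$, $\omega^*\mapsto1$ gives isomorphisms $\cV_r^\vee\cong\cO(-2)\otimes\cV_{3-r}(3)$. Under these, the three maps become $-d_3$, $d_2$ and $-d_1$. Hence the dual complex is a resolution of $\cO(-2)\otimes\cA(3)$, placed in cohomological degree 3.
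\end{proof}

\begin{theorem}\label{thm.cy}
$\La$ is graded bimodule Calabi-Yau of dimension 4 and of Gorenstein parameter 3.
\end{theorem}

\begin{proof}
Let $\cB=\cA^o\boxtimes\cA$ on $\PP^1\times\PP^1$, and identify $\PP^1$ with the diagonal $\Delta$. The sheaf $\cB$ is locally free, and $\cB|_\Delta=\cE$, so there is an exact sequence
\begin{equation}\label{eq.diag}
0\to\cO_{\PP^1\times\PP^1}(-\Delta)\otimes\cB\to\cB\to\cE\to0.
\end{equation}
The normal bundle of $\Delta$ is $\cO(2)$. Hence $\sExt^i_\cB(\cE,\cB)$ is $\cO(2)\otimes\cE$ for $i=1$, and is zero otherwise. By change of rings and Lemma \ref{lem.rel},
\begin{equation}\label{eq.loccy}
\sExt^i_\cB(\cA,\cB)\cong\cO(2)\otimes\sExt^{i-1}_\cE(\cA,\cE)\cong
\begin{cases}\cA(3)&\text{if } i=4,\\0&\text{if } i\neq4\end{cases}
\end{equation}
as graded bimodules.

Let $\cQ=(\cT^\vee\boxtimes\cT)\otimes\cB$. By \eqref{eq.tilt} and the K\"unneth formula, $\cQ$ has graded endomorphism algebra $\La^e$ and no higher self-extensions. Consider the triangle functor
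$$H=\RuHom_\cB(\cQ,-):\cD^+(\GrMod\cB)\to\cD(\GrMod\La^e),$$
where $\GrMod\cB$ is the category of all sheaves of graded $\cB$-modules. We have $H(\cQ)=\La^e$, so $H$ is fully faithful on the thick subcategory generated by the modules $\cQ(r)$, and sends it to perfect complexes. By the Euler sequences
\begin{equation}\label{eq.euler}
0\to\cO(j-1)\to\cO(j)^2\to\cO(j+1)\to0
\end{equation}
on the two factors, this subcategory contains the twists of $\cB(r)$ by all line bundles. By \eqref{eq.diag} and Lemma \ref{lem.rel}, it contains $\cA$. Since $H(\cA)=\operatorname{R}\Gamma(\cT\otimes\cA\otimes\cT^\vee)=\La$, we conclude that $\La$ is a perfect $\La^e$-module, and that
$$\uExt^i_{\La^e}(\La,\La^e)\cong\uExt^i_\cB(\cA,\cQ)$$
as graded left $\La^e$-modules.

By \eqref{eq.loccy}, the sheaf $\sExt^i_\cB(\cA,\cQ)\cong\cQ\otimes_\cB\sExt^i_\cB(\cA,\cB)$ vanishes for $i\neq4$. For $i=4$, it is
$$(\cT\otimes\cA)\otimes_\cA\cA(3)\otimes_\cA(\cA\otimes\cT^\vee)=(\cT\otimes\cA\otimes\cT^\vee)(3),$$
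where the two copies of $\La$ act through the two outer factors. The local-to-global spectral sequence and \eqref{eq.tilt} now give $\RuHom_{\La^e}(\La,\La^e)\cong\La(3)[-4]$.
\end{proof}

In particular, $\gldim\La=4$, and $\La$ is AS-regular over the Kronecker algebra by \cite[Theorem 3.5]{MU}.

\subsection{The Auslander Condition}

The following lemma adapts Levasseur's argument for lifting the Auslander condition \cite[Theorem 3.6]{Le} to a central element of degree 0.

\begin{lemma}\label{lem.aus}
Let $\cM\in\grmod\cA$, and let $\cN$ be a quasi-coherent graded submodule of $\sExt^i_\cA(\cM,\cA)$. Then $\sExt^j_{\cA^o}(\cN,\cA)=0$ for $j<i$.
\end{lemma}

\begin{proof}
It is enough to prove the graded Auslander condition for the stalk $A$ of $\cA$ at a closed point $q$. This ring is noetherian by Lemma \ref{lem.local}. A uniformizer $\tau$ at $q$ is a central regular element of $A$, and $S=A/\tau A$ is Auslander regular. All modules in this proof are finitely generated and graded, on either side. Their graded pieces are finitely generated over the local ring at $q$, so $N=\tau N$ implies $N=0$.

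Let $\mathsf C_i$ be the class of $A$-modules having a finite filtration whose factors are $S$-modules of grade at least $i$ over $S$. It is a Serre subcategory. Since $\uExt^{j+1}_A(N,A)\cong\uExt^j_S(N,S)$ for an $S$-module $N$, its members have grade at least $i+1$ over $A$.

Let $\mathsf D_i$ be the class of $A$-modules $N$ with $N/\tau N\in\mathsf C_i$. It is closed under quotients. If $N'\subset N\in\mathsf D_i$, then the $\tau$-torsion of $N/N'$ is killed by a power of $\tau$, so $N'\cap\tau^rN\subset\tau N'$ for $r\gg0$. Thus $N'/\tau N'$ is a subquotient of $N/\tau^rN\in\mathsf C_i$, and $\mathsf D_i$ is closed under submodules.

If $N$ has no $\tau$-torsion, then there is an injection
\begin{equation}\label{eq.inj}
\uExt^j_A(N,A)/\tau\uExt^j_A(N,A)\hookrightarrow\uExt^j_S(N/\tau N,S).
\end{equation}
For $N\in\mathsf D_i$, the $\tau$-torsion submodule lies in $\mathsf C_i$, and \eqref{eq.inj} applies to the quotient by it. Hence $j_A(N)\geq i$.

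Now let $M$ be any $A$-module, and $M'$ its $\tau$-torsion submodule. In the exact sequence
$$\uExt^i_A(M/M',A)\to\uExt^i_A(M,A)\to\uExt^i_A(M',A),$$
the first term lies in $\mathsf D_i$ by \eqref{eq.inj} and the Auslander condition for $S$. The last term lies in $\mathsf C_{i-1}$, as we see by filtering $M'$ by powers of $\tau$. So every submodule of the middle term is an extension of a member of $\mathsf C_{i-1}$ by a member of $\mathsf D_i$, and has grade at least $i$.
\end{proof}

\begin{theorem}\label{thm.aus}
$\La$ is Auslander regular.
\end{theorem}

\begin{proof}
The functors $\sExt^i_\cA(-,\cA)$ take torsion modules to torsion modules. For the module $\cO$, this holds because the dual of the resolution \eqref{eq.kos} is exact on every fiber in degrees greater than $-3$. The general case follows, since a torsion module is filtered by shifts of coherent $\cO$-modules, and these are resolved by vector bundles.

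Let $P_\bullet$ be a finite graded projective resolution of $M\in\grmod\La$. Then $G(P_\bullet)$ is a complex of locally free $\cA$-modules. Its zeroth homology is $G(M)$, and its higher homology is torsion by Theorem \ref{thm.noeth} (3). Since $\uHom_\La(P_\bullet,\La)=F'(\sHom_\cA(G(P_\bullet),\cA))$, we obtain
\begin{equation}\label{eq.comp}
\uExt^i_\La(M,\La)\approx F'(\sExt^i_\cA(G(M),\cA)).
\end{equation}

Let $N\neq0$ be a graded submodule of $\uExt^i_\La(M,\La)$, so that $i\leq4$. By \eqref{eq.comp}, we have $G'(N)\approx\cN$ for a submodule $\cN$ of $\sExt^i_\cA(G(M),\cA)$. Lemma \ref{lem.aus} and the left-hand version of \eqref{eq.comp} show that $\uExt^j_{\La^o}(N,\La)$ is finite dimensional for $j<i$.

Suppose that $j:=j(N)<i$, and put $E=\uExt^j_{\La^o}(N,\La)\neq0$. There is a triangle
$$E[-j]\to\RuHom_{\La^o}(N,\La)\to Y\to E[1-j]$$
where $Y$ has cohomology only in degrees at least $j+1$. Applying $\RuHom_\La(-,\La)$, we get an exact sequence
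$$H^{4-j}(N)\to\uExt^4_\La(E,\La)\to H^{5-j}(\RuHom_\La(Y,\La)).$$
The first term vanishes because $j<4$, and the last vanishes because $\gldim\La=4$. But the middle term is $DE(3)\neq0$ by \eqref{eq.dual}. Hence $j(N)\geq i$. The same argument applies to left modules, and the graded Auslander condition implies the ungraded one.
\end{proof}

\subsection{Growth}

\begin{lemma}\label{lem.hilb}
The Hilbert series of $e_i\La e_j$ is
$$H_{ij}(t)=\frac{1+3(m-1)t+3(m-1)t^2+t^3}{(1-t)^6}+\frac{i-j}{(1-t)^3}.$$
\end{lemma}

\begin{proof}
The ranks of the bundles $\cA_n$ have generating series $(1-t)^{-3}$. Let $\delta(t)=\sum_n(\deg\cA_n)t^n$. Taking the alternating sum of degrees in \eqref{eq.kos}, we get
$$(1-t)^3\delta(t)=\frac{3mt-3(2-m)t^2+2t^3}{(1-t)^3}.$$
By \eqref{eq.tilt} and the Riemann-Roch theorem, $H_{ij}(t)=\delta(t)+(1+i-j)(1-t)^{-3}$, which is the stated formula.
\end{proof}

We can now state the main result.

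\begin{theorem}\label{thm.main}
For every $m\geq1$, the algebra $\La$ is a noetherian, prime, Auslander regular, graded bimodule Calabi-Yau algebra which is not Cohen-Macaulay. In fact, $\gldim\La=4$ and $\GKdim\La=6$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm.noeth}, Theorem \ref{thm.cy} and Theorem \ref{thm.aus}, only the statements involving growth remain. Being noetherian and locally finite, $\La$ is finitely generated. The first numerator in Lemma \ref{lem.hilb} takes the value $6m-4\neq0$ at $t=1$. So $\dim_k\La_n$ is a polynomial in $n$ of degree 5, and $\GKdim\La=6$. A graded simple module has GK-dimension 0, and has grade 4 by \eqref{eq.dual}, so $\La$ is not Cohen-Macaulay.
\end{proof}

\begin{corollary}\label{cor.tensor}
For all integers $r\geq1$ and $d\geq4r$, there is an indecomposable noetherian graded bimodule Calabi-Yau algebra of dimension $d$ and of GK-dimension $d+2r$.
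\end{corollary}

\begin{proof}
Take $\La^{\otimes r}\otimes_kk[z_1,\dots,z_{d-4r}]$ with $\deg z_i=1$. It is noetherian by Theorem \ref{thm.noeth} (1), and Calabi-Yau of dimension $d$ by the K\"unneth formula. Its Hilbert series has a pole of order $6r+(d-4r)$ at $t=1$, and no other pole. It is indecomposable because its degree zero part $\La_0^{\otimes r}$ is.
\end{proof}

\begin{remark}\label{rem.length}
We may regrade $\La$ by giving $e_i\La_ne_j$ the degree $2n+i-j$, which we call the length. This is again a locally finite $\NN$-grading, and its degree zero part is $k\times k$. So the failure of the Cohen-Macaulay property is not caused by the radical of $\La_0$.
\end{remark}

\begin{remark}\label{rem.AV}
Over all of $\PP^1$, the cubics \eqref{eq.cubic} form a projective surface, and $\sigma$ acts on its smooth fibers by translations. The surjections $\cA(U)\to B$ in the proof of Lemma \ref{lem.local} glue to a map from $H^0(\cA)$ to a twisted homogeneous coordinate ring of this surface. Fiberwise translations are also the source of the examples of GK-dimension 5 in \cite{AV}.
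\end{remark}

\subsection{Beilinson Algebras}

The Beilinson algebra
$$\nabla\La=\End_{\GrMod\La}(\La\oplus\La(1)\oplus\La(2))$$
is finite dimensional with six simple modules. Since $\La$ is a noetherian AS-regular algebra over $\La_0$ of dimension 4 and of Gorenstein parameter 3, the algebra $\nabla\La$ is Fano of global dimension 3, and the tilting object $\pi(\La\oplus\La(1)\oplus\La(2))$ gives an equivalence $\cD^b(\tails\La)\cong\cD^b(\fmod\nabla\La)$, by \cite[Theorem 4.12, Theorem 4.14]{MM} (cf. \cite[Theorem 3.14]{MU}).

Let $K\cong\ZZ^6$ be the Grothendieck group of this category. Its Euler form $\chi$ is unimodular, so there is a unique automorphism $\Phi$ of $K$ with $\chi(\alpha,\Phi\beta)=-\chi(\beta,\alpha)$. On a smooth projective threefold, the corresponding operator is the multiplication by the anticanonical bundle, and $(\Phi-1)^4=0$.

\begin{theorem}\label{thm.fano}
The operator $\Phi$ is unipotent with a single Jordan block of size 6, and the values $\chi(\alpha,(\Phi-1)^5\beta)$ for $\alpha,\beta\in K$ generate the subgroup $3^5(6m-4)\ZZ$. In particular, the Fano algebras $\nabla\La$ for different values of $m$ have non-isometric Euler forms, and are not derived equivalent.
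\end{theorem}

\begin{proof}
By \eqref{eq.dual}, the local cohomology $\varinjlim_r\uExt^q_\La(\La/\La_{\geq r},\La)$ vanishes for $q\neq4$, and is concentrated in degrees at most $-3$ for $q=4$. By \cite[Proposition 7.2]{AZ}, for $n\geq0$ we have $\Hom(\pi\La,\pi\La(n))=\La_n$, and the higher extension groups vanish.

Let $\theta$ be the automorphism of $K$ induced by the shift, and $\epsilon_i$ the class of $\pi(e_i\La)$. The elements $\theta^r\epsilon_i$ with $0\leq r\leq2$ form a basis of $K$. Let $h_{ij}$ be the Hilbert polynomial of $e_i\La e_j$. By Lemma \ref{lem.hilb}, its leading term is $(6m-4)n^5/5!$, and we have
\begin{equation}\label{eq.chi}
\chi(\epsilon_j,\theta^n\epsilon_i)=h_{ij}(n)
\end{equation}
for $n\gg0$. Since $\chi$ is non-degenerate and $\theta$ is an isometry, it follows that $(\theta-1)^6=0$. Both sides of \eqref{eq.chi} are therefore polynomials in $n$, and it holds for all $n\in\ZZ$.

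Lemma \ref{lem.hilb} gives $H_{ij}(t^{-1})=t^3H_{ji}(t)$, that is, $h_{ij}(n)=-h_{ji}(-n-3)$. By \eqref{eq.chi}, this means that $\Phi=\theta^3$. Taking the fifth difference of $h_{ij}$ with step 3, we find that $\chi(\alpha,(\Phi-1)^5\beta)=3^5(6m-4)$ for any two basis elements $\alpha,\beta$. All the statements follow.
\end{proof}

\section{The Case of a Line}

The purpose of this last section is to describe the smallest example. We assume that $m=1$ and $(a,b,c)=(u,v,2u+4v)$. Then $u,v$ form a basis of $e_1\La_0e_0$, and $x,y,z$ form a basis of $e_0\La_1e_1$.

\subsection{A Presentation by a Quiver}

For $j\in\ZZ$, put $P_j=F(\cO(j)\otimes\cA)$. For $i=0,1$, we have $P_i=e_i\La$, and we write $k_i$ for its simple top.

\begin{lemma}\label{lem.res}
The minimal graded projective resolutions of $k_0$ and $k_1$ are
\begin{gather*}
0\to P_0(-3)\to P_1(-3)^2\to P_1(-2)^3\to P_1(-1)^3\to P_0\to k_0\to0,\\
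0\to P_1(-3)\to P_0(-2)^3\to P_0(-1)^3\to P_0^2\to P_1\to k_1\to0.
\end{gather*}
\end{lemma}

\begin{proof}
By \eqref{eq.van}, we have $H^1(\cO(j)\otimes\cA_n\otimes\cT^\vee)=0$ if $n+j\geq0$. Applying $F$ to \eqref{eq.kos}, and to \eqref{eq.euler} with $j=1$ tensored with $\cA$, we get exact sequences
$$0\to P_2(-3)\to P_1(-2)^3\to P_1(-1)^3\to P_0\to k_0\to0,\qquad 0\to P_0\to P_1^2\to P_2\to0.$$
Next we tensor the same two sequences with $\cO(-1)$ and apply $F$. Exactness is preserved in degrees $n\geq1$. In degree 0, the module $P_{-1}$ vanishes, and the map $P_0^2\to P_1$ given by $u,v$ has cokernel $k_1$. So we get exact sequences
$$0\to P_1(-3)\to P_0(-2)^3\to P_0(-1)^3\to P_{-1}\to0,\qquad 0\to P_{-1}\to P_0^2\to P_1\to k_1\to0.$$
Splicing each pair gives the two resolutions. They are minimal because all the matrix entries have positive length.
\end{proof}

\begin{theorem}\label{thm.quiver}
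Let $Q$ be the quiver with arrows $u,v:0\to1$ and $x,y,z:1\to0$. Then $\La$ is the quotient of $kQ$ by the six relations \eqref{eq.rel}.
\end{theorem}

\begin{proof}
We grade $\La$ by length as in Remark \ref{rem.length}. A summand $P_j(-n)$ in the resolution of $k_i$ is then generated in length $2n+i-j$. In Lemma \ref{lem.res}, the terms in homological degree 1 show that $\La$ is generated over $k\times k$ by its elements of length 1, so $kQ\to\La$ is surjective. The terms in homological degree 2 show that the kernel is generated by a six dimensional space of elements of length 3. The elements \eqref{eq.rel} are linearly independent in $kQ$. They vanish in $\La$, because $\cO$ is central in $\cA$ and $f_1,f_2,f_3$ vanish in $\cA$. Hence they generate the kernel.
\end{proof}

\begin{remark}
Lemma \ref{lem.res} gives a check on the growth. With respect to length, the matrix Hilbert series of $\La$ is the inverse of
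$$\begin{pmatrix}1+t^6&-3t+3t^3-2t^5\\-2t+3t^3-3t^5&1+t^6\end{pmatrix},$$
and the determinant of this matrix is $(1-t^2)^6$.
\end{remark}

\subsection{A Graded Isolated Singularity}

Put $e=e_0$ and $R=e\La e=H^0(\cA)$, with the original grading. Then $R$ is a noetherian connected graded domain with Hilbert series $(1+t^3)/(1-t)^6$. A finitely generated $R$-module $X$ is called maximal Cohen-Macaulay if $\Ext^i_R(X,R)=0$ for all $i>0$. We use the following result.

\begin{theorem}\textnormal{(\cite[Theorem 2.2]{AIR})}\label{thm.air}
Let $B$ be a noetherian bimodule Calabi-Yau algebra of dimension $d\geq2$, and $e\neq1$ an idempotent such that $B/(e)$ is finite dimensional. Then $eBe$ has finite injective dimension on both sides, and $Be$ is a maximal Cohen-Macaulay $eBe$-module with endomorphism algebra $B$ and stable endomorphism algebra $B/(e)$. Moreover, a maximal Cohen-Macaulay module $X$ lies in $\add Be$ if and only if $\Ext^i_{eBe}(Be,X)=0$ for $1\leq i\leq d-2$.
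\end{theorem}

\begin{theorem}\label{thm.cm}
The following hold.
\begin{enumerate}
\item $R$ is an AS-Gorenstein graded isolated singularity of dimension 4 and of Gorenstein parameter 3, and $\tails R\cong\tails\La$.
\item Up to isomorphism and shift, the indecomposable graded maximal Cohen-Macaulay $R$-modules are $R$, $M=e_1\La e$, and the syzygies $\Omega M$ and $\Omega^2M$. The Betti numbers of $M$ are $2,3,3,2,3,3,\dots$.
\item $R$ is not isomorphic to $A/(f)$ for any noetherian connected AS-regular algebra $A$ and any regular normal homogeneous element $f$ of positive degree.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The resolution of $k_1$ shows that $\La/(e)\cong k$, so Theorem \ref{thm.air} applies to $\La$ and to $\La^o$. In particular, $\La e$ and $e\La$ are finitely generated over $R$. By \cite[Lemma 2.7]{MU}, these facts imply that $(-)e:\tails\La\to\tails R$ is an equivalence, so $R$ is a graded isolated singularity. Applying $(-)e$ to the resolution of $k_0$ gives a resolution of $k$ by graded modules in $\add\La e$. Since $\RuHom_R(\La e,R)\cong e\La$, we get
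$$\RuHom_R(k,R)\cong\RuHom_\La(k_0,e\La)\cong k(3)[-4]$$
by \eqref{eq.dual}. The same argument works on the left.

(2) We have $\La e=R\oplus M$. Applying $(-)e$ to the resolution of $k_1$ gives an exact sequence
$$0\to M(-3)\to R(-2)^3\to R(-1)^3\to R^2\to M\to0.$$
Repeating it, we obtain a linear, hence minimal, free resolution of $M$. This gives the Betti numbers, and $\Omega^3M\cong M(-3)$.

We work in the stable category of graded maximal Cohen-Macaulay modules, where $[1]=\Omega^{-1}$. Let $\mathsf S$ be the set of objects $\Omega^iM(j)$ with $0\leq i\leq2$ and $j\in\ZZ$. It is closed under $[\pm1]$ up to isomorphism. By Theorem \ref{thm.air}, the ungraded stable endomorphism algebra of $M$ is $k$, and $\uExt^i_R(M,M)=0$ for $i=1,2$. Therefore each member of $\mathsf S$ has endomorphism algebra $k$, and there are no non-zero morphisms between different members.

A graded maximal Cohen-Macaulay module $X$ embeds in a finitely generated free module, so $\uHom_R(\La e,X)$ is finitely generated over $\La$. Its stable quotient is a module over $\La/(e)$, and so is finite dimensional. Applying this to $X$, $X[1]$ and $X[2]$, we see that
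$$X'=\bigoplus_{N\in\mathsf S}\Hom(N,X)\otimes_kN$$
is a finite direct sum, where $\Hom$ is taken in the stable category. The evaluation $X'\to X$ induces a bijection on $\Hom(N,-)$ for every $N\in\mathsf S$. Hence its cone $Y$ receives no non-zero morphism from $\mathsf S$. In particular, $\uExt^i_R(\La e,Y)=0$ for $i=1,2$, so $Y\in\add\La e$. As every map $\La e\to Y$ is stably zero, $Y$ is projective. Thus $X\cong X'$ in the stable category.

Each member of $\mathsf S$ is the minimal syzygy of a maximal Cohen-Macaulay module, so it has no free summand. Since its stable endomorphism algebra is $k$, it is indecomposable. The claim now follows from the Krull-Schmidt theorem in $\grmod R$.

(3) Suppose that $R\cong A/(f)$. By the Rees lemma, $\uExt^i_A(M,A)=0$ for $i\neq1$, so $M$ has projective dimension 1 over $A$. Since $M$ has two generators, there is an exact sequence $0\to L\to A^2\to M\to0$ with $L$ free. The rank of $L$ is at most 2 because $A$ is noetherian. Then the $R$-module $\Omega M$, which is a quotient of $L$, is generated by two elements. This contradicts (2).
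\end{proof}

\end{document}
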